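\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\s}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\newcommand{\LR}[1]{\langle #1\rangle}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split}#1\end{split}\end{equation}}

\begin{document}

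\title[Scattering to the ground state for the Zakharov system]{Scattering to the ground state for the radial Zakharov system in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial, finite energy solutions of the three-dimensional Zakharov system which stay near a ground state standing wave for all positive times. For every sound speed, and every frequency outside a countable set, we prove that each such solution splits in the energy space into a standing wave, a free Schr\"odinger wave and a free sound wave. These solutions form a Lipschitz hypersurface.

This determines the asymptotics in the ``trapped'' case of the recent classification by Guo and Nakanishi. We apply a localized virial argument to the perturbation of the ground state. The main new ingredient is the exclusion of embedded eigenvalues, by a continuation argument which reaches imaginary sound speeds.
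\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We consider the Zakharov system with sound speed $\al>0$,
\EQ{\label{Z}
 i\dot u+\De u=nu,\quad \dot n=-\al\De\phi,\quad \dot\phi=-\al(n+|u|^2),\qquad x\in\R^3,}
where $u$ is complex and $n,\phi$ are real. Eliminating $\phi$ gives the usual equation $\al^{-2}\ddot n-\De n=\De|u|^2$. All functions are radial, $r=|x|$, and the phase space is
\[ \vec u=(u,n,\phi)\in\HH:=H^1_{\rm rad}\times L^2_{\rm rad}\times\dot H^1_{\rm rad}. \]
The system is locally wellposed in $\HH$ by a contraction argument \cite{BC,GTV}. The existence time depends only on the norm of the data, the flow is smooth, and higher regularity persists. The mass $\|u\|_2^2$ and the energy
\[ E(\vec u)=\int_{\R^3}\Bigl[|\na u|^2+n|u|^2+\frac{n^2+|\na\phi|^2}{2}\Bigr]dx \]
are conserved. Let $U(t)$ be the unitary group on $\HH$ obtained by dropping $nu$ and $|u|^2$ from \eqref{Z}.

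Let $Q$ be the positive radial $H^1$ solution of $-\De Q+Q=Q^3$, and $Q_\om:=\sqrt\om\,Q(\sqrt\om\,x)$. Then $(e^{i\om t}Q_\om,-Q_\om^2,0)$ solves \eqref{Z}. We denote its orbit by
\[ \cS_\om:=\{(e^{i\theta}Q_\om,-Q_\om^2,0)\mid\theta\in\R\}. \]
The map $\vec u\mapsto(\la u,\la^2n,\la\phi)(\la^2t,\la x)$ changes $(\al,\om)$ into $(\la\al,\la^2\om)$, so only the ratio $\al/\sqrt\om$ matters.

Small radial solutions scatter, by Guo and Nakanishi \cite{GN1}. Below the ground state, Guo, Nakanishi and Wang \cite{GNW} obtained the dichotomy between scattering and growup. The latter goes back to Merle \cite{Me}; see Liu \cite{Liu} for blow-up in finite time at negative energy. Recently Guo and Nakanishi \cite{GN2} treated energies slightly above the ground state. They split the radial data into nine non-empty sets, according to whether the solution scatters, grows up, or is trapped by the ground state in each time direction. Trapping is an orbital property, and leaves open whether the solution settles down. For the cubic Schr\"odinger equation, which is the limit $\al\to\I$, trapped solutions scatter to a ground state, by Schlag \cite{Sch}, Beceanu \cite{Be} and Nakanishi and Schlag \cite{NS}. We know of no such result for \eqref{Z}. The obstacles are a quadratic nonlinearity which loses a derivative, the slow decay of sound waves, and a linearized operator whose continuous spectrum has no gap.

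Our main result is the following.

\begin{thm}\label{thm:main}
There is an at most countable set $\cA\subset(0,\I)$ with the following property. If $\al,\om_0>0$ and $\al/\sqrt{\om_0}\notin\cA$, then there is $\de_0>0$ such that for every solution $\vec u\in C([0,\I);\HH)$ of \eqref{Z} with
\EQ{\label{trapped}
 \de:=\sup_{t\ge0}\operatorname{dist}_\HH(\vec u(t),\cS_{\om_0})\le\de_0}
there exist $\om_+>0$, $z_+\in\HH$ and a real $C^1$ function $\theta(t)$ satisfying
\EQ{\label{resolution}
 \lim_{t\to\I}\bigl\|\vec u(t)-(e^{i\theta(t)}Q_{\om_+},-Q_{\om_+}^2,0)-U(t)z_+\bigr\|_\HH=0.}
Moreover $\dot\theta(t)\to\om_+$ and $|\om_+-\om_0|+\|z_+\|_\HH\lec\de$.
\end{thm}

No decay or regularity beyond the energy space is assumed, and there is no unverified spectral hypothesis. For each fixed $\al$, the decomposition \eqref{resolution} holds near $\cS_\om$ for an open set of $\om$ with countable complement. At these frequencies, trapping by the ground state is therefore the same as scattering to a ground state. We do not know whether $\cA$ is empty.

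From now on we rescale to $\om_0=1$, and write $\cS=\cS_1$, $\vec Q=(Q,-Q^2,0)$. The next result shows that \eqref{trapped} is a condition of codimension one. It holds for every $\al>0$. Its method is standard, and we include it to make the description self-contained.

\begin{thm}\label{thm:mfd}
There are a splitting $\HH=\Sigma_0\oplus\R e\oplus\R(iQ,0,0)$, with $\Sigma_0$ closed, and $0<\e_1\ll\de_1\ll1$ such that the following holds. For each $z_0\in\Sigma_0$ with $\|z_0\|_\HH\le\e_1$ there is exactly one $s\in[-\de_1,\de_1]$ for which the solution with data $\vec Q+z_0+se$ stays within distance $\de_1$ of $\cS$ for all $t\ge0$. The map $z_0\mapsto s$ is Lipschitz, and that solution stays within $O(\|z_0\|_\HH)$ of $\cS$.
\end{thm}

Our scheme has points in common with the work of Krieger, Nakanishi and Schlag \cite{KNS} on the critical wave equation. They control the ejection from the ground states by an energy distance, with the slowly varying scale frozen. They then exclude a return by a virial identity, localized at a large radius and integrated between two times at which the solution is near a ground state. The boundary terms are small, while the bulk has a sign. We use the ejection argument for Theorem \ref{thm:mfd}. For Theorem \ref{thm:main} we apply a similar virial argument to the perturbation of the ground state, in order to exclude recurrence inside the neighborhood. Here too the scale, which is now $\om$, can be frozen in the linearized operator.

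The major difference from \cite{KNS} is that no variational principle gives the bulk a sign. We replace it by a spectral fact: the linearized system has no oscillation which does not radiate. Such an oscillation would be an embedded eigenvalue. If there were uncountably many of them as $\al$ varies, they would fill a monotone analytic curve. Following that curve, if necessary into $\al^2<0$, leads to a regime where the two equations decouple and no eigenvalue exists.

Several other ideas are borrowed. The virial multiplier is a localization of the one in \cite{GNW}. Combining a large scale virial estimate with a second, local estimate is due to Kowalczyk, Martel and Mu\~noz \cite{KMM}, and the reduction by compactness to a linear Liouville property is in the spirit of Martel and Merle \cite{MM}. For the radiation we use the bilinear virial identity of \cite{PV,CGT} and a physical space version of the normal form in \cite{GN1}. We do not use the results of \cite{GN2}.

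We need two known facts about the operators $L:=-\De+1-Q^2$ and $L_+:=L-2Q^2$ on radial functions.
\begin{itemize}
\item[(L1)] $L\ge0$ and its kernel is spanned by $Q$. The operator $L_+$ has trivial kernel and exactly one negative eigenvalue, which is simple \cite{We,Kw}.
\item[(L2)] $L$ has no eigenvalue in $(0,1]$ and no resonance at $1$ (Costin, Huang and Schlag \cite{CHS}). In particular $L\ge1$ on $Q^\perp$.
\end{itemize}
Also, $Q$ and its derivatives are $O(e^{-r})$. We write $L^{-1}$ for the inverse on $Q^\perp$, and $\LR{\cdot,\cdot}$ for the $L^2$ product. Dots denote $\p_t$, primes denote $\p_r$, and constants may depend on $\al$.

\section{Ejection and the trapped solutions}

In this section we prove Theorem \ref{thm:mfd}. The frequency is frozen at $1$ and only the phase is modulated. Near $\cS$ there is a unique decomposition
\[ u=e^{i\theta}(Q+w),\quad w=a+ib,\quad n=-Q^2+m,\quad \LR{b,Q}=0, \]
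with $z:=(w,m,\phi)$ small. Let $\Sigma\subset\HH$ be the hyperplane $\LR{b,Q}=0$. With $\ga:=\dot\theta-1$, the system becomes
\EQ{\label{frozen}
 &\dot a=Lb+(m+\ga)b,\qquad \dot b=-La-Qm-\ga Q-(m+\ga)a,\\
 &\dot m=-\al\De\phi,\qquad \dot\phi=-\al(m+2Qa+|w|^2).}
Pairing the second equation with $Q$ gives $\ga=O(\|z\|_\HH)$. Put $q=(a,m)$ and $p=(b,\phi)$. The conserved action $S:=E+\|u\|_2^2$ expands as
\EQ{\label{action}
 &S(\vec u)-S(\vec Q)=\cP(q)+\cT(p)+\int m|w|^2dx,\\
 &\cP(q):=\LR{L_+a,a}+\tfrac12\|m+2Qa\|_2^2,\qquad \cT(p):=\LR{Lb,b}+\tfrac12\|\na\phi\|_2^2.}
We use the same letters for the associated bilinear forms.

\begin{lem}\label{lem:mode}
There exist $k>0$ and real $a_0,b_0,\phi_0\in H^1$, $m_0\in L^2$, with $0\ne a_0\perp Q$, such that
\[ ka_0=Lb_0,\quad kb_0=-La_0-Qm_0,\quad km_0=-\al\De\phi_0,\quad k\phi_0=-\al(m_0+2Qa_0). \]
\end{lem}
\begin{proof}
For $k\ge0$ let $T_k:=-\De(k^2/\al^2-\De)^{-1}$, and let $\nu(k)$ be the infimum of
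\[ \LR{La,a}+k^2\LR{L^{-1}a,a}-2\LR{T_kQa,Qa} \]
over $a\perp Q$ with $\LR{La,a}=1$. Multiplication by $Q$ is compact from $H^1$ to $L^2$. Hence $\nu$ is continuous, and positive for large $k$. The function $a=(r\p_r+\frac32)Q\perp Q$ has $\LR{L_+a,a}=-\frac34\|Q\|_4^4$, so $\nu(0)<0$. Choose $k>0$ with $\nu(k)=0$. A minimizing sequence has a weak limit $a_0\neq0$, at which the non-negative form vanishes. Put $m_0=-2T_kQa_0$, and define $b_0,\phi_0$ by the second and fourth equations. The first is then the Euler--Lagrange equation, and the third follows from the definition of $T_k$.
\end{proof}

Let $q_0=(a_0,m_0)$, $p_0=(b_0,\phi_0)$, normalized by $\cT(p_0)=1$, and let $B(q,p):=2\LR{a,b}+\al^{-1}\LR{m,\phi}$. The lemma gives
\[ \xi:=-\cP(q,q_0)=\tfrac k2B(q,p_0),\qquad \eta:=\cT(p,p_0)=\tfrac k2B(q_0,p), \]
and in particular $\cP(q_0)=-1$. By \eqref{frozen} and $a_0\perp Q$, the coordinates $\la_\pm:=(\xi\pm\eta)/2$ satisfy
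\EQ{\label{ode}
 \dot\la_\pm=\pm k\la_\pm+O(\|z\|_\HH^2).}
By (L1), $\cP$ is non-degenerate of index one, so it is coercive on $\{\xi=0\}$. Therefore
\[ \|z\|_*^2:=\cP(q)+\cT(p)+2\xi^2 \]
defines an equivalent norm on $\Sigma$, and \eqref{action} yields the energy distance
\EQ{\label{dist}
 S(\vec u)-S(\vec Q)+2\xi^2\sim\|z\|_\HH^2.}
Let $e\in\Sigma$ be the vector $(q_0,p_0)$ with the $Q$-component of $b_0$ removed. Then $\la_+(e)=1$ and $\la_-(e)=0$. Put $\Sigma_0:=\Sigma\cap\{\la_+=0\}$.

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
Let $\e=\|z_0\|_\HH>0$ be small and $|s|\le\e$, so that $|S(\vec u)-S(\vec Q)|\lec\e^2$. Suppose that $|\la_+|\le\e$ on $[0,t]$. By \eqref{ode}, $|\la_-|\lec\e+\sup_{[0,t]}\|z\|_\HH^2$ there. Hence \eqref{dist} and continuity give $\|z\|_\HH\lec\e$ on $[0,t]$. If $|\la_+(t)|=\e$, then $\p_t|\la_+|\ge k\e-C\e^2>0$, so the solution is ejected transversally. The two sets of $s\in[-\e,\e]$ for which this first happens with $\la_+=\e$, or with $\la_+=-\e$, are thus open and disjoint. They contain $\e$ and $-\e$ respectively. Some $s$ belongs to neither, and its solution is global with $\|z\|_\HH\lec\e$.

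For uniqueness we use the cone argument of \cite{BJ}. The map $z(0)\mapsto z(1)$ is $C^1$ near $0\in\Sigma$. Its derivative at $0$ is the linearized flow of \eqref{frozen}, which conserves $\cP+\cT$ and multiplies $\la_\pm$ by $e^{\pm k}$. It thus multiplies $e$ by $e^k$, and maps $\Sigma_0$ into itself without increasing
\[ \|z\|_*^2=2\la_+^2+2\la_-^2+\bigl(\cP+\cT+4\la_+\la_-\bigr). \]
Take two solutions staying within $\de_1$ of $\cS$, and write the difference of their $z$ at time $j$ as $s_je+v_j$ with $v_j\in\Sigma_0$. If $\de_1$ is small and $|s_j|\ge\|v_j\|_*$, then $|s_{j+1}|\ge e^{k/2}|s_j|$ and $|s_{j+1}|\ge\|v_{j+1}\|_*$. Since $s_j$ is bounded, we must have $|s_0|\le\|v_0\|_*$. This gives both the uniqueness and the Lipschitz bound.
\end{proof}

\section{Spectral structure}

In this section we exclude non-radiating oscillations of the linearized system. Define $\cA$ as the set of $\al>0$ for which
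\EQ{\label{eig}
 Lb=\s a,\qquad La+Qm=\s b,\qquad -\al^2\De(m+2Qa)=\s^2m}
has, for some real $\s\ne0$, a non-zero radial solution with $\na a,\na b,a/r,b/r,m\in L^2$. This class includes resonances at the thresholds $\s=\pm1$.

\begin{prop}\label{prop:spec}
$\cA$ is at most countable.
\end{prop}
\begin{proof}
We may assume that the solution is real and $\s>0$. It is smooth by elliptic regularity. Put $\ka=\s/\al$, and pass to the half-line by
\[ (A,B,M)=r(a,b,m),\quad F=A+B,\quad G=A-B,\quad p=QA,\quad N=M+2p. \]
In this proof $L=-\p_r^2+1-Q^2$, with the Dirichlet condition at $0$. All the above functions vanish at $0$, and
\EQ{\label{sys}
 (L-\s)F+QM=0,\qquad (L+\s)G+QM=0,\qquad N''+\ka^2N=2\ka^2p.}
We have $A\ne0$. Otherwise $B=crQ$ and $M=c\s r$, which forces $c=0$. Note also that $A=LB/\s\perp rQ$.

Since $F,G=O(r^{1/2})$, the source $p$ decays exponentially. As $N\in L^2$, it follows that
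\EQ{\label{Volt}
 N(r)&=2\ka\int_r^\I\sin(\ka(s-r))\,p(s)\,ds,\\
 M(r)&=2\int_r^\I\cos(\ka(s-r))\,p'(s)\,ds=-\frac2\ka\int_r^\I\sin(\ka(s-r))\,p''(s)\,ds.}
Similarly, $F',G'\in L^2$ implies that $G$ decays exponentially, and so does $F$ if $\s\ne1$. For $\s=1$, $F$ is bounded. We show that only countably many pairs $(\s,\ka)$ occur, treating three ranges of $\s$ in turn.

\medskip\noindent{\bf Step 1}: $0<\s<1$.
Let $R_\ka$ be the operator with kernel $\ka^{-1}\sin(\ka\min(r,s))\cos(\ka\max(r,s))$. For any $p$ decaying exponentially, $N=-2\ka^2R_\ka p$ solves the last equation of \eqref{sys} with $N(0)=0$. It decays, and is then given by \eqref{Volt}, if and only if
\[ \Gamma:=\int_0^\I\sin(\ka s)\,p(s)\,ds=0. \]
On $\mathfrak h:=(rQ)^\perp\subset L^2(0,\I)$, let $H_\ka$ be the self-adjoint operator with the form
\[ \|Lc\|_2^2-2\LR{(1+\ka^2R_\ka)p,p},\qquad p=QA,\quad A=L^{1/2}c. \]
The operator $Q(1+\ka^2R_\ka)Q$ is bounded on $L^2$, compact from $H^1$ to $L^2$, and holomorphic for $|\im\ka|<1/2$. So $H_\ka$ is a holomorphic family of type (B) in the sense of \cite[Ch.~VII]{Ka}. It is bounded below locally uniformly in $\ka$, and its essential spectrum is $[1,\I)$. The equation $H_\ka c=\la c$ reads
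\EQ{\label{weak}
 \LR{LA,\tilde A}+\LR{QM,\tilde A}=\la\LR{L^{-1}A,\tilde A}\quad\text{for all }\tilde A\in H^1_0\cap\mathfrak h,}
with $M=-2(1+\ka^2R_\ka)p$.

Let $Z_1$ be the set of $(\la,\ka)\in(-\I,1)\times(0,\I)$ such that $H_\ka$ has an eigenvector with eigenvalue $\la$ and $\Gamma=0$. A solution of \eqref{eig} with $0<\s<1$ gives $(\s^2,\ka)\in Z_1$. It is essential that we also allow $\la\le0$, which corresponds to $\al^2\le0$. We claim that $Z_1$ is countable.

First we bound $\la$ from below on $Z_1$. Insert the first formula for $M$ from \eqref{Volt} in $\LR{M,p}$ and integrate by parts in $r$, using $p(0)=0$. This gives
\[ |\LR{M,p}|\le2\ka^{-1}\|p'\|_1^2\lec\ka^{-1}\LR{LA,A}. \]
Since $L\ge1$ on $\mathfrak h$, \eqref{weak} implies
\EQ{\label{lowbd}
 \la\ge1-C/\ka\qquad\text{for }(\la,\ka)\in Z_1\text{ with }\ka\text{ large}.}

Next let $Z_1^*$ be the set of points of $(-\I,1)\times(0,\I)$ all of whose neighborhoods contain uncountably many points of $Z_1$. It is relatively closed, and non-empty if $Z_1$ is uncountable. Let $(\la_*,\ka_*)\in Z_1^*$. By Rellich's theorem, the eigenvalues of $H_\ka$ near $\la_*$ are given, for $\ka$ near $\ka_*$, by finitely many analytic functions $\la_j(\ka)$. They have analytic orthonormal eigenvectors $c_j(\ka)$, and the corresponding $\Gamma_j(\ka)$ are analytic.

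We can find an analytic non-vanishing eigenvector with $\Gamma\equiv0$. If the functions $\la_j$ are distinct, the eigenvalues are simple for $\ka\ne\ka_*$ near $\ka_*$. Then the zeros of some $\Gamma_j$ accumulate at $\ka_*$, so $\Gamma_j\equiv0$. If instead $\la_1\equiv\la_2$, say, we take $\Gamma_2c_1-\Gamma_1c_2$ divided by a suitable power of $\ka-\ka_*$, or $c_1$ if $\Gamma_1\equiv0$. Thus an analytic graph $\la=\la(\ka)$ through $(\la_*,\ka_*)$ lies in $Z_1$, hence in $Z_1^*$.

For two points on this graph, labelled $1$ and $2$, equation \eqref{weak} and $2p=N+\ka^{-2}N''$ give
\[ (\la_1-\la_2)\LR{L^{-1}A_1,A_2}=\LR{N_1,p_2}-\LR{N_2,p_1}=\tfrac12(\ka_1^{-2}-\ka_2^{-2})\LR{N_1',N_2'}. \]
Letting the points merge, we see that $d\la/d\ka\le0$.

Now consider the set of $\ka\ge\ka_*$ such that $(\la,\ka)\in Z_1^*$ for some $\la\le\la_*$. It is closed, because $H_\ka$ is locally bounded below. By what we just proved, it contains a right neighborhood of each of its points. So it equals $[\ka_*,\I)$, and by the same argument the points $(\la,\ka)$ in question lie in $Z_1$. This contradicts \eqref{lowbd}, and the claim follows.

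\medskip\noindent{\bf Step 2}: $\s>1$.
For $\s,\ka>0$ let $\beta=\sqrt{1+\s}$. Consider the solution $Y=(F,G,N)$ of \eqref{sys}, with no condition at $0$, such that $e^{\beta r}Y\to(0,1,0)$ as $r\to\I$. It is obtained from the Volterra equations from $\I$ with kernels
\[ \frac{\sin(\sqrt{\s-1}\,(s-r))}{\sqrt{\s-1}},\qquad\frac{\sinh(\beta(s-r))}{\beta},\qquad\frac{\sin(\ka(s-r))}{\ka}. \]
In the unknown $e^{\beta r}Y$ the full kernels are $O(e^{-s})$, also for nearby complex parameters. So $Y$ is unique and analytic in $(\s,\ka)$, including across $\s=1$.

If $\s>1$, every exponentially decaying solution is a multiple of $Y$. Indeed, each use of the equations improves the decay of $F$ and $N$ by a factor $e^{-r}$, and that of $G$ as well until it reaches $e^{-\beta r}$. It therefore suffices to show that
\[ Z_2:=\{(\s,\ka)\in(0,\I)^2\mid Y(0)=0\} \]
is countable. By Step 1, its part in $\s<1$ is countable.

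Let $(\s_0,\ka_0)\in Z_2$, with solution $Y_0$. Substitute $M=N-Q(F+G)$ in \eqref{sys} and divide the last equation by $-\ka^2$. The resulting system is symmetric, and Green's formula gives
\begin{align*}
 h(\s,\ka)&:=F(0)F_0'(0)+G(0)G_0'(0)+\ka_0^{-2}N(0)N_0'(0)\\
 &\phantom{:}=(\ka^{-2}-\ka_0^{-2})\LR{N',N_0'}-(\s-\s_0)\bigl(\LR{F,F_0}-\LR{G,G_0}\bigr).
\end{align*}
At $(\s_0,\ka_0)$ we get $\p_\ka h\le0$ and $\p_\s h=-4\s_0\LR{L^{-1}A_0,A_0}<0$. Since $h=0$ on $Z_2$, this set is locally contained in an analytic graph $\s=\s(\ka)$, with non-positive slope at $\ka_0$. By analyticity of $Y(0)$ along the graph, either $(\s_0,\ka_0)$ is isolated in $Z_2$, or the graph lies in $Z_2$. In the latter case it is non-increasing, since the slope condition holds at each of its points.

The non-isolated points thus form a closed subset of $\{\s\ge1,\ \ka>0\}$, which is locally a non-increasing graph. If there is one such point $(\s_0,\ka_0)$, then as in Step 1 there are points $(\s,\ka)\in Z_2$ with $1\le\s\le\s_0$ and $\ka$ arbitrarily large. For these, the Volterra equation
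\[ F(r)=\int_r^\I\frac{\sin(\sqrt{\s-1}\,(s-r))}{\sqrt{\s-1}}\,(QM-Q^2F)(s)\,ds \]
and $G=-(L+\s)^{-1}QM$ give $\|F\|_{W^{2,\I}}+\|G\|_{H^2}\lec\|M\|_\I$, uniformly in $\ka$. Then \eqref{Volt} yields
\[ \|M\|_\I\lec\ka^{-1}\|p''\|_1\lec\ka^{-1}\|M\|_\I. \]
For large $\ka$ this forces $M=0$ and so $Y=0$, a contradiction. Hence $Z_2$ is discrete.

\medskip\noindent{\bf Step 3}: $\s=1$.
By (L2), for each $M\in L^\I$ the equation $(L-1)F=-QM$ has a unique bounded solution with $F(0)=0$, and $\|F\|_{W^{2,\I}}\lec\|M\|_\I$. Put $G=-(L+1)^{-1}QM$ and $p=Q(F+G)/2$, and let $T_\ka M$ be the first integral for $M$ in \eqref{Volt}. The operator $T_\ka$ is compact on $L^\I$ and holomorphic for $|\im\ka|<1/2$. By the second integral, its norm is $O(1/\ka)$ as $\ka\to+\I$. The analytic Fredholm theorem shows that $M=T_\ka M$ has a non-zero solution only for a discrete set of $\ka$.

\medskip
Since $\al=\s/\ka$, the three steps prove the proposition.
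\end{proof}

\section{The virial estimate and local decay}

From now on $\al\notin\cA$, and $\vec u$ satisfies \eqref{trapped} with $\de$ small. In this section we prove that the perturbation is locally square integrable in time.

We now modulate the frequency as well. Since $\LR{\p_\om Q_\om,Q_\om}\ne0$, the implicit function theorem gives $C^1$ functions $\theta(t),\om(t)$ such that
\[ u=e^{i\theta}(Q_\om+w),\quad w=a+ib,\quad n=-Q_\om^2+m,\quad\LR{a,Q_\om}=\LR{b,Q_\om}=0, \]
and $z:=(w,m,\phi)$ satisfies $\|z\|_\HH+|\om-1|\lec\de$. The functions $Q_\om$, $\p_\om Q_\om$ and their derivatives are $O(e^{-3r/4})$. With $\ga:=\dot\theta-\om$, we have
\EQ{\label{mod}
 &i\dot w+\De w=(\dot\theta-Q_\om^2+m)w+Q_\om m+\ga Q_\om-i\dot\om\,\p_\om Q_\om,\\
 &\dot m=-\al\De\phi+\dot\om\,\p_\om(Q_\om^2),\qquad\dot\phi=-\al(m+2Q_\om a+|w|^2).}

We use two families of decreasing weights,
\[ \mu_R:=(1+r/R)^{-3/2}\quad(R\ge1),\qquad\mu^\e:=(\e+r)^{-1/2}(1+r)^{-1}\quad(0<\e\le1), \]
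and the limit $\mu^0$. For each weight $\mu$ put
\[ \|z\|_\mu^2:=\int_{\R^3}\mu\Bigl[|\na w|^2+\frac{|w|^2}{r^2}+|m|^2+|\na\phi|^2+\frac{|\phi|^2}{r^2}\Bigr]dx. \]
Let $d(t):=\|z(t)\|_{\mu_1}$ and $\ell(t):=\|e^{-r/4}w(t)\|_2$, so that $\ell\lec d\le\|z\|_\mu$ and $d\lec\de$. Differentiating the orthogonality conditions gives
\EQ{\label{param}
 |\dot\om|\lec d\,\ell,\qquad|\ga|\lec|\LR{Q_\om^2,m}|+d\,\ell\lec d.}

Let $(W,A,M,\Phi)=r(w,a,m,\phi)$. Hardy's inequality on each interval $(0,R)$ implies $\int\mu|W|^2r^{-2}dr\le4\int\mu|W'|^2dr$ for decreasing $\mu$. Hence
\[ \|z\|_\mu^2\sim\int_0^\I\mu\,\bigl[|W'|^2+M^2+\Phi'^2\bigr]dr. \]
If $i\dot Y+Y''=VY+\Xi$ with $V$ real, then $\rho=|Y|^2$ and $j=\im(\bar YY')$ satisfy
\EQ{\label{local}
 &\dot\rho=-2j'+2\im(\bar Y\Xi),\\
 &\p_tj=(\tfrac12\rho''-2|Y'|^2)'-V'\rho+\re(\bar\Xi Y'-\bar Y\Xi').}
So if $Y(0)=0$ and $\psi(r):=\int_0^r\mu$, then
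\EQ{\label{vir1}
 \frac{d}{dt}\int_0^\I\psi j\,dr=\int_0^\I\Bigl[2\mu|Y'|^2-\tfrac12\mu''\rho+V(\psi\rho)'+\re\bar\Xi(2\psi Y'+\mu Y)\Bigr]dr.}
For $\mu=\mu_R$ and $\mu=\mu^\e$ the main term is coercive:
\EQ{\label{coer}
 \int_0^\I\bigl[2\mu|Y'|^2-\tfrac12\mu''|Y|^2\bigr]dr\ge\frac45\int_0^\I\mu|Y'|^2dr.}
For $\mu=(c+r)^{-3/2}$ this follows from $\int(c+r)^{-7/2}|Y|^2\le\frac{16}{25}\int\mu|Y'|^2$, which is one integration by parts. The other family is a superposition of these weights, since $\mu^\e=\frac12\int_0^1\tau^{-1/2}(\tau\e+1-\tau+r)^{-3/2}d\tau$. Uniformly over both families we also have
\EQ{\label{wts}
 \psi\lec R,\qquad\psi/r\lec(1+r)^{1/2}\mu,\qquad\mu\lec1+r^{-1/2},}
where $R=1$ for $\mu^\e$.

\begin{lem}\label{lem:virial}
For $\mu=\mu_R$ or $\mu^\e$, and all $T>0$,
\[ \int_0^T\|z\|_\mu^2\,dt\lec R\de^2+\int_0^T\!\!\int_{\R^3}\mu e^{-r/2}|w|^2\,dx\,dt. \]
The constant and the required smallness of $\de$ are independent of $R,\e,T$.
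\end{lem}
\begin{proof}
Let $I:=\int_0^\I\psi\,[\im(\bar WW')+\al^{-1}M\Phi']\,dr$, so that $|I|\lec R\de^2$. The wave part of \eqref{mod} reads
\[ \dot M=-\al\Phi''+\dot\om\,r\p_\om(Q_\om^2),\qquad\dot\Phi=-\al(M+2Q_\om A+|W|^2/r). \]
We combine it with \eqref{vir1}. The constant $\dot\theta$ in the potential drops out, and the terms $\psi Q_\om MA'$ and $\psi M(|W|^2)'/r$ cancel between the two equations. We obtain
\begin{align*}
 \dot I={}&\int\bigl[2\mu|W'|^2-\tfrac12\mu''|W|^2+\tfrac12\mu(M^2+\Phi'^2)\bigr]dr+\int\Bigl(\mu+\frac\psi r\Bigr)\frac{M|W|^2}{r}\,dr\\
 &+\int\bigl[\psi(Q_\om^2)'|W|^2+(\mu Q_\om-2\psi Q_\om')MA\bigr]dr\\
 &-\ga\int\bigl[2\psi(rQ_\om)'+\mu rQ_\om\bigr]A\,dr+O\bigl(|\dot\om|\,\|z\|_\mu\bigr).
\end{align*}
This is computed for smooth solutions. All terms are continuous on $\HH$, so the integrated identity extends to $\vec u$ by approximation.

The first integral is at least $c\|z\|_\mu^2$ by \eqref{coer}. For the cubic term, note that $\mu(r)|W(r)|^2/r\le\int_0^r\mu|W'|^2$. Hence
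\[ \int\mu(1+r)\frac{|W|^4}{r^2}\,dr\lec\|z\|_\mu^2\int\frac{1+r}{r}|W|^2dr\lec\de^2\|z\|_\mu^2, \]
and by \eqref{wts} and Cauchy--Schwarz the cubic term is $O(\de\|z\|_\mu^2)$. By \eqref{param} and \eqref{wts}, the remaining terms are bounded by
\[ C\|z\|_\mu\Bigl(\int\mu e^{-r/2}|W|^2dr\Bigr)^{1/2}+C\de\|z\|_\mu^2. \]
Thus $\dot I\ge c\|z\|_\mu^2-C\int\mu e^{-r/2}|w|^2dx$, and we integrate over $[0,T]$.
\end{proof}

The last term in the lemma involves only a weak norm of $w$, and carries no factor $R$. This allows us to absorb it by compactness, at each time frequency $\s$ and with $\om$ frozen at $1$. For complex radial $a,b,m,\phi$ and $\ga\in\mathbb C$, put
\begin{align*}
 \mathfrak e_\s:=\bigl(&i\s a-Lb,\ \ i\s b+La+Qm+\ga Q,\ \ i\s m+\al\De\phi,\\
 &i\s\phi+\al(m+2Qa),\ \ \LR{a,Q},\ \ \LR{b,Q}\bigr).
\end{align*}
Let $|\mathfrak e_\s|_R$ be its norm in $H^{-1}(\{r<R\})^4\times\mathbb C^2$. In the next lemma $w$ stands for the pair $(a,b)$.

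\begin{lem}\label{lem:freq}
For every $\eta>0$ there is $R\ge1$ such that for all $\s\in\R$ and all $z,\ga$,
\[ \|e^{-r/4}w\|_2\le\eta\,(\|z\|_{\mu_R}+|\ga|)+R\,|\mathfrak e_\s|_R. \]
\end{lem}
\begin{proof}
Otherwise there are $\s_j,z_j,\ga_j$ with $\|e^{-r/4}w_j\|_2=1$, $\|z_j\|_{\mu_j}+|\ga_j|\le1/\eta$ and $|\mathfrak e_{\s_j}|_j\to0$. Along a subsequence $\ga_j\to\ga$, and $z_j\to z$ weakly on bounded sets. By Rellich's compactness theorem and the bound on $\|z_j\|_{\mu_1}$, we have $\|e^{-r/4}w\|_2=1$. Since $\mu_j\nearrow1$, the limit satisfies $\na w,w/r,m\in L^2(\R^3)$.

The first two components of $\mathfrak e$ show that $\s_jw_j$ is bounded in $H^{-1}_{\rm loc}$. As $w\neq0$, $\s_j$ is bounded, so we may assume $\s_j\to\s$. Then $\mathfrak e_\s=0$.

If $\s\ne0$, then $(a,-ib-\ga Q/\s,m)$ solves \eqref{eig}, and so vanishes because $\al\notin\cA$. Together with $b\perp Q$, this gives $w=0$.

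If $\s=0$, then $m=-2Qa$, $Lb=0$ and $L_+a=-\ga Q$. These equations imply $a,b\in H^2$. Since $L_+\p_\om Q_\om|_{\om=1}=-Q$, (L1) shows that $b$ is a multiple of $Q$ and $a=\ga\p_\om Q_\om|_{\om=1}$. The orthogonality conditions again give $w=0$. Both cases contradict $\|e^{-r/4}w\|_2=1$.
\end{proof}

\begin{prop}\label{prop:decay}
If $\de$ is small enough, then for all $R\ge1$
\EQ{\label{iled}
 \int_0^\I\|z\|_{\mu_R}^2\,dt\lec R\de^2,\qquad\int_0^\I\|z\|_{\mu^0}^2\,dt\lec\de^2.}
Moreover $\om(t)$ has a limit $\om_+$, and $\ga(t)\to0$, $\|w(t)\|_3\to0$ as $t\to\I$.
\end{prop}
\begin{proof}
Let $T>2$, and let $\chi(t)$ be piecewise linear, equal to $1$ on $[1,T-1]$ and to $0$ outside $[0,T]$. Fix $\eta$, and take $R$ from Lemma \ref{lem:freq}. Apply that lemma to the time Fourier transform of $\chi\cdot(a,b,m,\phi,\ga)$.

By \eqref{mod}, $\mathfrak e_\s$ is the Fourier transform of two kinds of terms. Those containing $\dot\chi$ have size $O_R(\de)$ in $|\cdot|_R$, and occur on a set of times of length $2$. The others are $mw$, $\ga w$, $|w|^2$, the multiples of $\dot\om$, and the linear terms whose coefficients are $O(|\om-1|)$. By \eqref{param} and $L^{3/2}\subset H^{-1}$, they have size $O_R(\de\|z\|_{\mu_R})$. Plancherel's theorem and Lemma \ref{lem:virial} give
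\begin{align*}
 \int_0^T\ell^2dt&\le C_R\de^2+(C\eta^2+C_R\de^2)\int_0^T\|z\|_{\mu_R}^2dt\\
 &\le C_R\de^2+(C\eta^2+C_R\de^2)\int_0^T\ell^2dt,
\end{align*}
where $C$ does not depend on $R$. Choose first $\eta$ and then $\de$ small. It follows that $\int_0^\I\ell^2dt\lec\de^2$.

Lemma \ref{lem:virial} now gives the first bound in \eqref{iled} for every $R$. Since $\int\mu^\e e^{-r/2}|w|^2dx\lec d^2$, it also gives the second, on letting $\e\to0$. By \eqref{param}, $\|\dot\om\|_{L^1}\lec\de^2$, so $\om$ converges.

The function $\ell^2$ is integrable and Lipschitz, so $\ell\to0$. The $H^1$ bound and the radial Sobolev inequality then give $\|w\|_3\to0$. Similarly, $\|e^{-r/2}m\|_{H^{-1}}$ is Lipschitz and $O(d)$, whence
\EQ{\label{mweak}
 \|e^{-r/2}m(t)\|_{H^{-1}}^3\lec\int_t^\I d^2\,ds\to0.}
By \eqref{param}, $\ga\to0$.
\end{proof}

\section{Scattering of the radiation}

It remains to show that the radiation is asymptotically free. The function $y:=e^{i\theta}w$ solves
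\EQ{\label{yeq}
 i\dot y+\De y=my+gm+f_1,}
where $g:=e^{i\theta}Q_\om$ and $f_1:=e^{i\theta}(\ga Q_\om-Q_\om^2w-i\dot\om\,\p_\om Q_\om)$. By \eqref{param},
\EQ{\label{src}
 |g|+|\na g|+|\dot g|\lec e^{-3r/4},\qquad\|e^{r/2}gm\|_2+\|e^{r/2}f_1\|_{H^1}\lec d.}
The potential $m$ is only in $L^2$, so we cannot differentiate \eqref{yeq} in $x$. We use instead the equation for $\dot m$, together with a bilinear virial identity.

In this section $\mu=\mu^0$. Fix a smooth function $\zeta(r)$ which vanishes for $r\le1/2$ and equals $1$ for $r\ge1$. For a radial function $v$ on $J\times\R^3$, put $Y=rv$, $Z=\zeta Y$ and
\begin{gather*}
 K:=\sup_J\|v\|_{H^1},\qquad D:=\|\mu^{1/2}(|\na v|+|v|/r)\|_{L^2(J\times\R^3)},\\
 P:=\|(|Z|^2)'\|_{L^2(J\times(0,\I))}.
\end{gather*}
These control the quadratic term in the wave equation:
\EQ{\label{Theta}
 \Theta:=\bigl\|\mu^{-1/2}\bigl(|\na|v|^2|+|v|^2/r\bigr)\bigr\|_{L^2(J\times\R^3)}\lec KD+P.}
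Indeed, $\Theta^2\lec\iint\mu^{-1}r^{-2}\bigl(|(|Y|^2)'|+|Y|^2/r\bigr)^2dr\,dt$. For $r\ge1$ we use $\mu^{-1}r^{-2}\lec1$ and Hardy's inequality for $|Z|^2$. For $r\le1$ we use $|Y|^2\lec rK^2$, which gives $\mu^{-1}r^{-2}|Y|^2\lec\mu K^2$.

\begin{lem}\label{lem:linear}
Let $f$ be a radial Schwartz function and $h=e^{it\De}f$. Let $J=[T,\tau]$ with $T\ge1$, $t_0\in J$ and $v_0\in H^1_{\rm rad}$. Then
\EQ{\label{veq}
 i\dot v+\De v=mv+(g+h)m+f_1,\qquad v(t_0)=v_0}
has a unique solution in $L^\I(J;H^1)$, and
\[ K+D+P^{1/2}\lec\|v_0\|_{H^1}+\e_f(T). \]
Here $\e_f(T)$ is independent of $\tau$ and tends to $0$ as $T\to\I$. The implicit constant is independent of $f,T,\tau$.
\end{lem}
\begin{proof}
The difference of two solutions has constant $L^2$ norm, which gives uniqueness. For existence, replace $m$ and $\phi$ by their convolutions with a radial mollifier. The convolution of $\mu$ with the mollifier is $O(\mu)$. So the bounds on $m$ and $\na\phi$ in $L^\I L^2$ and in the weighted norms persist, as does \eqref{mweak}. So does the equation for $\dot m$, with its last term mollified. The new problem has a solution in $C(J;H^1)$. For it $K,D,P$ are finite, by Strichartz estimates, and the identities below are justified by a standard approximation. It suffices to prove the bound uniformly for this solution, and then to pass to a weak limit.

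Put $f_2:=(g+h)m$ and $\e:=C_f\bigl[(\int_T^\I d^2dt)^{1/3}+T^{-1/2}\bigr]$. We have $\|h\|_{W^{1,\I}}+\|\dot h\|_\I\le C_ft^{-3/2}$. Combining this with \eqref{src} and \eqref{mweak}, we get for $C_f$ large
\EQ{\label{forcing}
 &\iint|f_1+f_2|\,(|\na v|+|v|+|v|/r)\,dx\,dt\le\e(K+D),\qquad\sup_J|\LR{f_2,v}|\le\e K,\\
 &\int_J\Bigl[|\LR{\dot f_2,v}|+|\LR{(-\De+m)v+f_2,f_1}|\Bigr]dt\le\e(K+D)+\e^2.}
In the last line, the term $-\al\De\phi$ in $\dot m$ and the term $-\De v$ are integrated by parts once.

First apply \eqref{vir1} to $Y$, with $V=m$, $\Xi=r(f_1+f_2)$ and the weights $\mu^{\e'}$, and let $\e'\to0$. For these weights $\psi\lec1$ and $\mu^{\e'}\lec1/r$. So the potential term is at most $C\int|m|(|\na|v|^2|+|v|^2/r)\,dx$, and \eqref{coer} and \eqref{iled} give
\EQ{\label{Dest}
 D^2\lec K^2+\de\Theta+\e(K+D).}

Next extend $Z$ by zero to $\R$. It solves $i\dot Z+Z''=mZ+\Xi$ with $\Xi=\zeta r(f_1+f_2)+2\zeta'Y'+\zeta''Y$, and
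\[ \iint|\Xi|(|Z|+|Z'|)\,dr\,dt\lec\e(K+D)+D^2. \]
Let $\rho=|Z|^2$, $j=\im(\bar ZZ')$ and $\Lambda=\operatorname{sign}*\rho$, so that $\Lambda'=2\rho$ and $|\Lambda|+\rho\lec K^2$. From \eqref{local} and $\rho|Z'|^2=j^2+\rho'^2/4$ we obtain
\begin{align*}
 \frac d{dt}\int\Lambda j\,dr={}&2\|\rho'\|_2^2+\int m(2\rho^2+\Lambda\rho')\,dr\\
 &+2\re\int\bar\Xi(\Lambda Z'+\rho Z)\,dr+2\int j\,\bigl(\operatorname{sign}*\im(\bar Z\Xi)\bigr)dr.
\end{align*}
On the line we have
\EQ{\label{GN}
 \|\rho\|_\I^{3/2}\lec\|\rho\|_1^{1/2}\|\rho'\|_2,}
so $\|\rho^2\|_2\lec K^2\|\rho'\|_2$. By \eqref{iled}, the norm of $m$ in $L^2(\{r>1/2\};dr\,dt)$ is $O(\de)$. Hence
\[ P^2\lec K^4+\de K^2P+K^2\bigl(\e(K+D)+D^2\bigr), \]
and so $P\lec K(K+D+\e)$. Together with \eqref{Theta} and \eqref{Dest}, this gives
\EQ{\label{DP}
 D\lec K+\e,\qquad P+\Theta\lec K(K+\e).}

Finally we use the energy identity
\begin{align*}
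 &\frac d{dt}\Bigl[\int(|\na v|^2+m|v|^2)\,dx+2\re\LR{f_2,v}\Bigr]\\
 &\qquad=\int\dot m|v|^2dx+2\re\LR{\dot f_2,v}+2\re\LR{(-\De+m)v+f_2,-if_1},
\end{align*}
and $|\p_t\|v\|_2^2|\le2\int|f_1+f_2||v|\,dx$. Here
\[ \int\dot m|v|^2dx=\al\int\na\phi\cdot\na|v|^2dx+O(|\dot\om|K^2), \]
whose time integral is $O(\de\Theta+\de^2K^2)$. Also $|\int m|v|^2dx|\lec\de K^2$. By \eqref{forcing} and \eqref{DP},
\[ K^2\lec\|v_0\|_{H^1}^2+\de K(K+\e)+\e(K+\e). \]
Since $\de$ is small, $K\lec\|v_0\|_{H^1}+\e$, and \eqref{DP} completes the proof.
\end{proof}

We apply the lemma with $f=0$ and $v_0=y(1)$. By uniqueness $v=y$, so $K,D,P,\Theta$ are finite for $y$ on $[1,\I)$. By \eqref{GN} and Hardy's inequality, this implies
\EQ{\label{ybd}
 ry\in L^6_tL^\I(r\ge1),\qquad y\in L^4_{t,x}.}

\begin{prop}\label{prop:scatt}
$U(-t)(y,m,\phi)(t)$ converges in $\HH$ as $t\to\I$.
\end{prop}
\begin{proof}
We proceed in three steps.

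\medskip\noindent{\bf Step 1}: The sound wave.
Let $(m^0,\phi^0)$ be a smooth free wave of unit energy. The wave part of the virial computation, without sources, gives $\|\mu^{1/2}\na\phi^0\|_{L^2_{t,x}}\lec1$. By \eqref{mod},
\[ \frac d{dt}\bigl[\LR{m,m^0}+\LR{\na\phi,\na\phi^0}\bigr]=\dot\om\LR{\p_\om(Q_\om^2),m^0}-\al\LR{\na(2Q_\om a+|y|^2),\na\phi^0}. \]
We know that $\dot\om\in L^1$. By \eqref{iled} and $\Theta<\I$, also $\mu^{-1/2}\na(2Q_\om a+|y|^2)\in L^2_{t,x}$. So the integral of the right side over $(t_1,t_2)$ tends to $0$ as $t_1\to\I$, uniformly in $t_2$ and in the free wave. This is the Cauchy criterion in $L^2\times\dot H^1$.

\medskip\noindent{\bf Step 2}: The Schr\"odinger wave in $L^2$.
Let $h$ be a radial free Schr\"odinger wave with $\|h(0)\|_{H^2}\le1$, and put $\mathcal F:=gm+f_1$. Then $\p_t\int y\bar h\,dx=-i\int(my+\mathcal F)\bar h\,dx$. We show that the integral of this over $(t_1,t_2)$ tends to $0$ as $t_1\to\I$, uniformly in $t_2$ and $h$.

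By Strichartz estimates, $h$ is bounded in $L^2_tL^6_x\cap L^4_{t,x}\cap L^\I_{t,x}$. The term with $\mathcal F$ is $O(\int d\,\|h\|_6\,dt)$ by \eqref{src}, which is acceptable. In the other term we substitute $m=-\dot\phi/\al-2Q_\om a-|y|^2$ and integrate by parts in $t$:
\begin{align*}
 \iint my\bar h={}&-\frac1\al\Bigl[\int\phi y\bar h\,dx\Bigr]_{t_1}^{t_2}-\iint\Bigl[(2Q_\om a+|y|^2)y+\frac i\al\phi\mathcal F\Bigr]\bar h\\
 &-\frac i\al\iint\Bigl[\na\phi\cdot(\bar h\na y-y\na\bar h)+\phi my\bar h\Bigr].
\end{align*}
The boundary terms are $O(\|\phi\|_6\|y\|_3)$, which tends to $0$. The first space-time integral is bounded by
\[ C\int d\,\|h\|_6\,dt+\|y\|_{L^4_{t,x}}^3\|h\|_{L^4_{t,x}}, \]
with all norms taken over $t>t_1$.

We split the last integral into the unit ball and the shells $R\le r<2R$, $R=1,2,4,\dots$. On such a shell,
\begin{gather*}
 \|\na\phi\|_{L^2L^2}+\|m\|_{L^2L^2}\lec R^{1/2},\qquad\|\na y\|_{L^3L^2}+\|\na h\|_{L^3L^2}\lec R^{1/3},\\
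 \|y\|_{L^6L^\I}+\|h\|_{L^6L^\I}\lec R^{-1},\qquad\|h\|_{L^3L^2}\lec R^{2/3},\qquad\|\phi\|_{L^\I L^\I}\lec R^{-1/2}.
\end{gather*}
The first bound is \eqref{iled}. The second follows from \eqref{iled}, from its analogue for $h$ given by \eqref{vir1}, and from interpolation with $L^\I L^2$. The third is \eqref{ybd}, together with the one-dimensional Strichartz estimate for $rh$. The fourth interpolates $L^2L^6$ and $L^\I L^2$, and the fifth is the radial Sobolev inequality.

The shell thus contributes $O(R^{-1/6})$, which is summable. On the unit ball we use $\na\phi,m,\na y\in L^2L^2$, $y\in L^2L^6$, $\phi\in L^\I L^6$ and $h\in L^\I H^2$. On each fixed region, the $L^2L^2$ norms of $\na\phi$ and $m$ over $t>t_1$ tend to $0$. By dominated convergence the whole sum tends to $0$.

Therefore $e^{-it\De}y(t)$ converges in $H^{-2}$. Since it is bounded in $H^1$, it converges in $L^2$ to some $y_+\in H^1$.

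\medskip\noindent{\bf Step 3}: The Schr\"odinger wave in $H^1$.
Given $\eta>0$, choose a radial Schwartz function $f$ with $\|y_+-f\|_{H^1}\le\eta$, and let $h=e^{it\De}f$. For $\tau>T$, let $v_\tau$ solve \eqref{veq} on $[T,\tau]$ with $v_\tau(\tau)=e^{i\tau\De}(y_+-f)$. By Lemma \ref{lem:linear},
\[ \|v_\tau(T)\|_{H^1}\lec\eta+\e_f(T). \]
The difference $y-h-v_\tau$ solves $i\dot v+\De v=mv$. Its $L^2$ norm is thus constant and equal to $\|y(\tau)-e^{i\tau\De}y_+\|_2$, which tends to $0$ by Step 2. Hence $v_\tau(T)\to y(T)-h(T)$ in $L^2$ as $\tau\to\I$. By weak lower semicontinuity of the $H^1$ norm,
\[ \|y(T)-e^{iT\De}y_+\|_{H^1}\lec\eta+\e_f(T). \]
Let $T\to\I$ and then $\eta\to0$.
\end{proof}

We can now finish the proof of Theorem \ref{thm:main}. The set $\cA$ is at most countable by Proposition \ref{prop:spec}. For $\al\notin\cA$ we have
\[ \vec u=(e^{i\theta}Q_\om,-Q_\om^2,0)+(y,m,\phi). \]
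Proposition \ref{prop:decay} gives $\om\to\om_+$ and $\dot\theta=\om+\ga\to\om_+$. Let $z_+$ be the limit in Proposition \ref{prop:scatt}. Then \eqref{resolution} holds, and $|\om_+-1|+\|z_+\|_\HH\lec\de$ follows from the same bound on $|\om-1|+\|z\|_\HH$. \qed

\end{document}
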